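\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Po}{\mathsf{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

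\title[Torus Orbits at the Optimal Scale]{Equidistribution of Periodic Torus Orbits at the Optimal Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that packets of periodic torus orbits on inner forms of $\mathbf{SL}_n$, $n\ge3$, attached to number fields without intermediate subfields, equidistribute at every scale that their volume permits. For example, the ideal lattices of such a field of discriminant $D$ equidistribute in almost every ball of radius $D^{-1/(2n(n-1))+\varepsilon}$, and this exponent is best possible. The theorem covers division algebras, Bowen balls, congruence covers, and almost all translates of an arbitrary subset of a packet. No splitting condition is imposed.

The proof combines arithmetic separation of orbits, small split primes, and a form of the high entropy method driven by incidence bounds modulo $p$ and $p^2$.
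\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The ideal classes of a number field of degree $n$ and absolute discriminant $D$ form a packet of periodic torus orbits, of total volume $D^{1/2+o(1)}$, in an arithmetic quotient of $\mathbf{SL}_n(\R)$ or of an inner form. Linnik \cite{Linnik} asked whether these packets equidistribute. A finer question allows the test sets to shrink as $D$ grows. Volume imposes a scale below which most test sets miss the packet. We show that in higher rank equidistribution persists down to this scale.

\subsection{Linnik's Basic Lemma}
The classical case $n=2$ includes the $d^{1/2+o(1)}$ primitive integral points on a sphere of radius $\sqrt d$. Their equidistribution was proved by Linnik under a splitting condition and by Duke \cite{Duke} in general. Linnik's argument rests on his basic lemma, which bounds the number of pairs of nearby points by essentially its expected value, at all distances down to the mean spacing; see \cite{EMV,ELMV3}. Equidistribution in almost all caps of normalized area $d^{-1/2+\varepsilon}$ was deduced from the Lindel\"of hypothesis by Bourgain, Rudnick and Sarnak \cite{BRS}. Humphries and Radziwi\l\l{} \cite{HR} proved an unconditional analogue for thin annuli.

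\subsection{Higher Rank}
Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1,ELMV2} brought measure rigidity to the problem and proved equidistribution for totally real cubic fields in the space of lattices. Lemke Oliver, Thorner and Zaman \cite{LTZ} treated almost all totally real fields of prime degree. Recent preprints of OpenAI \cite{OAI} treat all totally real fields of prime degree, and those of degree $4$ or $6$ without intermediate subfields. These are results about fixed test functions on the split group.

For general inner forms, Khayutin \cite{Kh} separated the orbits in a packet by invariants of the double torus quotient. Under Galois, ramification and splitting conditions he showed that a limit probability measure has at least $1/(2(n-1))$ of the maximal entropy. He left open the generalization of the basic lemma. Wieser and Yang \cite{WY} obtained further entropy bounds from a uniform version of the rank one lemma. We know of no earlier result in higher rank that reaches the scale imposed by volume.

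\subsection{Ideal Lattices}
We first state a special case of our theorem. Fix $n\ge3$, and call a number field \emph{primitive} if its only proper subfield is $\Q$. This is automatic in prime degree, and it follows from the $2$-transitivity assumed in \cite{Kh}.

For each signature fix a linear identification $\R^{r_1}\times\mathbb{C}^{r_2}\simeq\R^n$. Let $\KK$ have degree $n$. The lattices $z\mathfrak a$ of covolume one, with $\mathfrak a$ a fractional ideal and $z\in(\KK\otimes\R)^\times$, are parametrized by a compact abelian group of dimension $n-1$. Let $\mu_\KK$ be the image of its Haar probability measure in $\mathbf{SL}_n(\Z)\backslash\mathbf{SL}_n(\R)$. Let $m$ be the invariant probability measure on this space, and let $B_\delta$ be the ball of radius $\delta$ about the identity in a left-invariant Riemannian metric.

\begin{theorem}\label{thm:lattices}
Fix $\varepsilon>0$. Let $\KK$ run through primitive fields of degree $n$ with $D\to\infty$, and let $\delta\to0$ with
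\[
\delta\ge D^{-\frac1{2n(n-1)}+\varepsilon}.
\]
Then $\mu_\KK(xB_\delta)=(1+o(1))\,m(xB_\delta)$ for all $x$ outside a set of measure $o(1)$.
\end{theorem}

The $\delta$-neighborhood of the support of $\mu_\KK$ has measure at most $D^{1/2+o(1)}\delta^{n(n-1)}$. Hence the exponent is sharp.

\subsection{Inner Forms and Packets}
Fix a central simple algebra $B$ of degree $n\geq3$ over $\Q$, a maximal order $\OO\subset B$, and a submultiplicative norm on $B\otimes\R$. Put $\G=\mathbf{SL}_1(B)$ and $[\G]=\G(\Q)\backslash\G(\A)$, and normalize the Haar measure $m$ of $\G(\A)$ by $m([\G])=1$. Let $K(q)<\G(\A_f)$ be the principal congruence subgroup of level $q$ defined by $\OO$. By strong approximation $[\G]/K(q)=\Gamma(q)\backslash\G(\R)$, where $\Gamma(q)=\G(\Q)\cap K(q)$.

A subfield $\KK\subset B$ of degree $n$ defines the maximal torus $\T<\G$ of its elements of norm one. The group $[\T]=\T(\Q)\backslash\T(\A)$ is compact, and we give it its Haar probability measure. Fix a maximal torus $H<\G(\R)$, split or not. We call $[\T]g$ a \emph{packet of maximal type} if $g\in\G(\A)$ satisfies $g_\infty^{-1}\T(\R)g_\infty=H$ and $g_f^{-1}\OO_\KK g_f\subset\widehat\OO$.

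Fix Haar measures $m_H$ and $m_\infty$ on $H$ and $\G(\R)$, and a compact set $\Omega\subset\G(\R)$. For a Borel set $U\subset\Omega$ of positive measure put
\[
w(U)=\sup_{y\in\G(\R)}\frac{m_H(H\cap yU^{-1})}{m_\infty(U)} .
\]
Thus $1/w(U)$ measures the size of $U$ transversally to $H$.

\begin{theorem}\label{thm:packets}
Fix $\varepsilon>0$. Let $[\T]g$ be a packet of maximal type attached to a primitive field of discriminant $D$. Let $S\subset[\T]$ have measure $\sigma>0$, let $(q,D)=1$, and assume
\[
q^{n(n-1)}\,w(U)\le\sigma D^{1/2-\varepsilon}.
\]
For $\tau\in[\T]$ let $F^\tau$ be the density on $\Gamma(q)\backslash\G(\R)$, relative to the invariant probability measure, of the point $\tau sgu$, where $s\in S$ and $u\in U$ are uniform and independent. Then, uniformly in all these data,
\[
\int_{[\T]}\|F^\tau-1\|_{L^1}\,d\tau\longrightarrow0\qquad(D\to\infty).
\]
\end{theorem}

For $S=[\T]$ the integrand does not depend on $\tau$. In particular, the packets equidistribute on the compact quotients arising from division algebras, and they equidistribute in the congruence covers of level up to $D^{1/(2n(n-1))-\varepsilon}$. At the other extreme, $S$ may correspond to one periodic orbit, of volume $R$. Then almost every individual orbit in the packet equidistributes in almost all $\delta$-balls, provided $\delta^{-n(n-1)}\le RD^{-\varepsilon}$.

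\begin{remark}
Let $U$ be a Bowen ball for $a\in H$ and the time interval $[-\ell,\ell]$. Then $w(U)\ll\exp(2\ell h_{\mathrm{Haar}}(a))$. So almost every Bowen ball receives its expected mass as long as $2\ell h_{\mathrm{Haar}}(a)\le(\frac12-\varepsilon)\log D$. The separation argument of \cite[\S8]{Kh} bounds this mass by $D^{-1/2+o(1)}$ only once $2\ell h_{\mathrm{Haar}}(a)$ reaches $(n-1)\log D$. The ratio of these times is the factor $2(n-1)$ in the entropy bound. Theorem \ref{thm:packets} removes this loss, and is an almost everywhere form of the basic lemma in higher rank.
\end{remark}

\subsection{Main Theorem: Toric Poincar\'e Series}
The general statement needs neither maximal type nor primitivity. Let $\KK\subset B$ be any subfield of degree $n$, and let $\rho\ge0$ be a Borel function on $\T(\Q)\backslash\G(\A)$ with $\int\rho\,dm=1$. We say that $\rho$ has \emph{height at most $N$} if
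\begin{enumerate}
\item $\rho$ is right invariant under $K(q)$ for some $q\le N$, and
\item there is a generator $\theta$ of $\KK$ with $y^{-1}\theta y\in\{b\in B\otimes\R:\|b\|\le N\}\times\widehat\OO$ whenever $\rho(y)\ne0$.
\end{enumerate}
For $\tau\in[\T]$ put $\rho^\tau(y)=\rho(\tau^{-1}y)$. For a subfield $\MM\subset\KK$ let $\mathbf L_\MM$ be its centralizer in $\G$. Define
\[
\Po\rho(x)=\sum_{\gamma\in\T(\Q)\backslash\G(\Q)}\rho(\gamma x),\qquad
\Po_\MM\rho(x)=\sum_{\gamma\in\T(\Q)\backslash\mathbf L_\MM(\Q)}\rho(\gamma x).
\]

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. Let $\rho$ have height at most $N$, and assume that
\begin{equation}\label{eq:small}
\Po_\MM\rho^\tau\le N^{-\varepsilon}\quad\text{for all $\tau\in[\T]$ and all subfields $\Q\ne\MM\subset\KK$.}
\end{equation}
Then, uniformly in $\KK$ and $\rho$,
\[
\int_{[\T]}\|\Po\rho^\tau-1\|_{L^1([\G])}\,d\tau\longrightarrow0\qquad(N\to\infty).
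\]
\end{theorem}

For primitive $\KK$, condition \eqref{eq:small} is just $\rho\le N^{-\varepsilon}$. Some condition of this kind is needed, because $\Po\rho\ge\Po_\MM\rho$.

\begin{remark}
The proof uses the recent zero-free half-plane for Dedekind zeta functions \cite{CT,Liu}, which extends \cite{QRH}. It enters only through Lemma \ref{lem:primes}. We obtain no rate of convergence, and no statement about every ball or about the second moment.
\end{remark}

\subsection{An Overview of the Proof}

\subsubsection*{Separation.}
Several sheets of the thickened packet pass through a typical point. At a split prime $p$, each sheet selects an apartment in the building of $\mathbf{SL}_n(\Q_p)$. We measure the information needed to specify a convex piece of this apartment. Two sheets whose apartments share a singular segment at many primes must lie in a common proper subalgebra. This is a variant, at many primes at once, of the separation arguments in \cite{ELMV1,Kh}. It shows that information grows linearly in all singular directions, with positive probability.

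\subsubsection*{Rigidity.}
As $p\to\infty$ the normalized information converges to a random submodular function with stationary increments. We show that linear growth forces maximal growth. The model is the high entropy method of Einsiedler and Katok \cite{EK}, including its product structure. Their commutator argument is replaced by incidence bounds, in the tradition of \cite{BKT}. For the dictionary between incidences and the Heisenberg group, compare \cite{FOP}.

\subsubsection*{Spectral gap.}
If the information at a point is maximal, the sheets through it spread over very many Hecke neighbors. By the spectral gap this cannot happen on the small set where $\Po\rho$ is large. A variance estimate, in the spirit of Linnik's method as presented in \cite{EMV}, then gives equidistribution. The argument takes place at auxiliary primes and asks for no regularity of $\rho$ at the real place. This is why it loses nothing at small scales.

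\subsection{Organization of the paper}
In \S\ref{sec:setting} we choose the auxiliary primes and define the information. In \S\ref{sec:separation} we prove its linear growth. In \S\ref{sec:incidence} we prove the incidence estimates, and in \S\ref{sec:rigidity} the rigidity theorem. In \S\ref{sec:main} we prove Theorem \ref{thm:main}, and in \S\ref{sec:packets} we deduce Theorems \ref{thm:packets} and \ref{thm:lattices}.

\section{The General Setting}\label{sec:setting}
Until \S\ref{sec:packets}, $\rho$ satisfies the hypotheses of Theorem \ref{thm:main}, with level $q$ and generator $\theta$, and $N$ is large. Implied constants may depend on $B$, $\OO$ and the norm. Note that $\theta$ is an algebraic integer and $|\disc\theta|\le(2N)^{n(n-1)}$.

\subsection{Small Split Primes}
By the theorem of Cureton and Thorner \cite[Theorem 1.1]{CT}, see also \cite{Liu}, there is $\sigma_0<1$ such that $\zeta_{\mathbb L}(s)\ne0$ for $\operatorname{Re}s>\sigma_0$ and every number field $\mathbb L$ of degree at most $n!$. The following consequence is standard, cf.\ \cite{FSW}.

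\begin{lemma}\label{lem:primes}
There is $C=C(n)$ such that at least $(\log N)^2$ primes $p\le(\log N)^C$ split completely in $\KK$.
\end{lemma}
\begin{proof}
Let $\mathbb L$ be the normal closure of $\KK$, so that $\log|\disc\mathbb L|\ll\log N$. Fix $\sigma_1\in(\sigma_0,1)$. On the line $\operatorname{Re}s=\sigma_1$ we have $\zeta_{\mathbb L}'/\zeta_{\mathbb L}\ll\log N+\log(2+|s|)$. Mellin inversion therefore gives
\[
\sum_{\mathrm N\mathfrak a\le x}\Lambda_{\mathbb L}(\mathfrak a)\Bigl(1-\frac{\mathrm N\mathfrak a}x\Bigr)=\frac x2+O(x^{\sigma_1}\log N).
\]
Ideals other than unramified primes of degree one contribute $O((x^{1/2}+\log N)\log x)$. Take $x=(\log N)^C$ with $C$ large.
\end{proof}

Let $\PP$ be the set of these primes with $p\ge\log N$ and $p\nmid q\disc\theta$. Then $|\PP|\ge\frac12(\log N)^2$. For $p\in\PP$ the algebra $B$ splits at $p$, and we identify $\OO\otimes\Z_p$ with $\mathbf M_n(\Z_p)$. Put $K_p=\mathbf{SL}_n(\Z_p)$, and let $A_p$ be the diagonal torus of $\mathbf{SL}_n(\Q_p)$. The eigenvalues of $\theta$ lie in $\Z_p$ and are distinct modulo $p$. So every integral conjugate of $\theta$ is conjugate under $K_p$ to one fixed diagonal matrix. Hence there is $g_p\in\G(\Q_p)$ with $g_p^{-1}\theta g_p$ diagonal and
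\begin{equation}\label{eq:support}
\{y\in\G(\Q_p):y^{-1}\theta y\in\mathbf M_n(\Z_p)\}=g_pA_pK_p,\qquad g_pA_p=\T(\Q_p)g_p .
\end{equation}

\subsection{Spectral Gap}
Put $a_p=\diag(p^{n-1},p^{-1},\dots,p^{-1})\in A_p$. If $f_1,f_2\in L^2([\G])$ are right $K_p$-invariant, then
\begin{equation}\label{eq:gap}
\int f_1(x)f_2(xa_p)\,dm=\int f_1\,dm\int f_2\,dm+O\bigl(p^{-1}\|f_1\|_2\|f_2\|_2\bigr).
\end{equation}
Indeed, by strong approximation the functions of mean zero include no nonzero $\G(\Q_p)$-invariant vector. For such a representation and $n\ge3$, Oh \cite[Theorem 1.1]{Oh} bounds the matrix coefficient of two spherical unit vectors at $a_p$ by the Harish-Chandra function of $\mathbf{PGL}_2(\Q_p)$ at $\diag(p^n,1)$. This is at most $(n+1)p^{-n/2}$.

\subsection{Shapes}
A \emph{shape} is an integer $n\times n$ matrix $t$ with $t_{ii}=0$ and $t_{ik}\le t_{ij}+t_{jk}$ for all $i,j,k$. Shapes describe convex pieces of an apartment. We order them entrywise and write $|t|=\sum t_{ij}$. The entrywise maximum $t\vee t'$ of two shapes is a shape. So is the translate $t+\xi$ by $\xi\in\Z^n$, with entries $t_{ij}+\xi_i-\xi_j$. A \emph{cut} is a nonempty proper subset $I\subset\{1,\dots,n\}$. Let $e_I$ be the shape with entries $1$ on $I\times I^c$ and $0$ elsewhere.

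For $p\in\PP$ define an order and a compact open subgroup by
\[
\OO_{p,t}=\{b\in\mathbf M_n(\Q_p):b_{ij}\in p^{t_{ij}}\Z_p\},\qquad K_{p,t}=\OO_{p,t}\cap\G(\Q_p).
\]
Then $K_{p,t}\cap K_{p,t'}=K_{p,t\vee t'}$. If the entries of $a\in A_p$ have valuations $\xi$, then $aK_{p,t}a^{-1}=K_{p,t+\xi}$. The units of $\OO_{p,t}$ have additive density $1+O(1/p)$, since the determinant is a nonzero polynomial modulo $p$. Also $\det\OO_{p,t}^\times=\Z_p^\times$. It follows that
\begin{equation}\label{eq:index}
[K_{p,t}:K_{p,t'}]\le2p^{|t'|-|t|}\qquad(t\le t').
\end{equation}
For a family of shapes $\bt=(t_p)_{p\in\PP}$ put $K_\bt=\prod_pK_{p,t_p}$. These groups act freely on $[\G]$ and on $\T(\Q)\backslash\G(\A)$.

\subsection{Information}
Sample a $K_0$-orbit in $\T(\Q)\backslash\G(\A)$ according to $\rho$. By \eqref{eq:support}, its points $y$ with $y_p\in g_pA_p$ for all $p\in\PP$ form one orbit of $\prod_p(A_p\cap K_p)$. Choose $Y$ uniformly in this orbit. Let $\tau\in[\T]$ be uniform and independent of $Y$, and let $X\in[\G]$ be the image of $\tau Y$. For $a\in A_p$ put $\tilde a=g_pag_p^{-1}\in\T(\Q_p)$. Then $Ya=\tilde aY$, and therefore
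\begin{equation}\label{eq:stationary}
(\tilde a\tau,Xa)\text{ has the same law as }(\tau,X).
\end{equation}

Let $F_\bt^\tau$ be the conditional density, given $\tau$, of $Xk$ with $k$ uniform in $K_\bt$. For $\bt\ge0$ we have
\begin{equation}\label{eq:rhot}
F_\bt^\tau=\Po\rho_\bt^\tau,\quad \rho_\bt=[K_0:K_\bt]\,\rho\,\one_{V_\bt},\quad V_\bt=\{y:y_p\in g_pA_pK_{p,t_p}\text{ for }p\in\PP\}.
\end{equation}
In particular $F_0^\tau=\Po\rho^\tau$. In general $F^\tau_\bt$ is the $K_\bt$-average of $F^\tau_{\bt\vee0}$.

Suppose a random variable $W$ takes finitely many values given $Z$. Its \emph{information} $\iota(W|Z)$ is minus the logarithm of the conditional probability, given $Z$, of the value taken by $W$.

\begin{lemma}\label{lem:info}
For $u>0$ each of the following has probability at most $e^{-u}$.
\begin{enumerate}
\item[(a)] $\iota(W|Z)>\log R+u$, where $W$ takes at most $R$ values given $Z$.
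\item[(b)] $\iota(W|Z,W')>\iota(W|Z)+u$.
\item[(c)] $\iota(W_1,\dots,W_k|Z)>\sum_j\iota(W_j|Z)+u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on $Z$. The variables $1/(R\Pr(W))$, $\Pr(W)\Pr(W')/\Pr(W,W')$ and $\prod_j\Pr(W_j)/\Pr(W_1,\dots,W_k)$ have expectation at most $1$. Apply Markov's inequality.
\end{proof}

Put $Z_\bt=(\tau,XK_\bt)$. For $\bt\le\bt'$ we have
\begin{equation}\label{eq:info}
\exp\bigl(-\iota(Z_{\bt'}|Z_\bt)\bigr)=\frac{F^\tau_{\bt'}(X)}{[K_\bt:K_{\bt'}]\,F^\tau_\bt(X)} .
\end{equation}
We write $Z_{p,t}$ and $F^\tau_{p,t}$ when $\bt$ equals $t$ at $p$ and $0$ at the other primes. Define
\[
h_p(t,t')=\frac{\iota(Z_{p,t'}|Z_{p,t})}{\log p}\qquad(t\le t').
\]

\section{Separation of Torus Orbits}\label{sec:separation}

\begin{lemma}\label{lem:algebra}
A proper subalgebra $R\subset B$ that contains a field of degree $n$ has center different from $\Q$. The center lies in every field of degree $n$ contained in $R$.
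\end{lemma}
\begin{proof}
Over $\overline\Q$ the algebra $R$ contains the diagonal matrices, so it is spanned by matrix units. The pairs $(i,j)$ that occur define a preorder, invariant under a transitive Galois action. All the sets $\{j:i\preceq j\}$ thus have the same size, which forces the preorder to be symmetric. Hence $R\otimes\overline\Q$ is block diagonal with at least two blocks. The last claim holds because a field of degree $n$ is its own centralizer in $B$.
\end{proof}

\begin{proposition}\label{prop:separation}
Let $J\ge1$ and $\QQ\subset\PP$ satisfy $\prod_{p\in\QQ}p^J\ge N^{2n^4}$. Choose a cut $I_p$ for each $p\in\QQ$. Let $t_p=Je_{I_p}$ for $p\in\QQ$, and $t_p=0$ otherwise. Then
\[
\exp\bigl(-\iota(Z_\bt|Z_0)\bigr)\ll N^{-\varepsilon}/F_0^\tau(X).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:rhot} and \eqref{eq:info} it suffices to show that $\Po(\rho^\tau\one_{V_\bt})(x)\ll N^{-\varepsilon}$ for all $x\in\G(\A)$. Suppose $\gamma_1$ and $\gamma_2$ both contribute to this sum. Put $\theta_i=\gamma_i^{-1}\theta\gamma_i$, and let $R$ be the algebra that they generate. It is spanned by words of length at most $n^2$ in $\theta_1,\theta_2$. For any $n^2$ such words $b_j$ consider
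\[
\Delta=\det\bigl(\operatorname{Trd}(b_jb_k)\bigr)\in\Q.
\]
The elements $x^{-1}\theta_ix$ are integral at all finite places and have norm at most $N$ at infinity. So $\Delta\in\Z$ and $\Delta\ll N^{2n^4}$. For $p\in\QQ$ both $x_p^{-1}\theta_ix_p$ lie in $\OO_{p,t_p}$, whose discriminant is $p^{2|t_p|}$. Hence $\prod_{p\in\QQ}p^{2J}$ divides $\Delta$, and $\Delta=0$. The trace form is nondegenerate, so $R\ne B$.

By Lemma \ref{lem:algebra} there is a subfield $\Q\ne\MM\subset\KK$ with $\gamma_2^{-1}\MM\gamma_2\subset\Q(\theta_1)$. Fix $\gamma_1$. There are $O(1)$ choices for $\MM$ and its embedding in $\Q(\theta_1)$. Each choice determines the coset $\mathbf L_\MM(\Q)\gamma_2$, and by \eqref{eq:small} each coset contributes at most $N^{-\varepsilon}$.
\end{proof}

\begin{proposition}\label{prop:growth}
There is $c=c(n,\varepsilon)>0$ such that for every fixed integer $J\ge1$ and every event $\mathcal A$,
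\[
\frac1{|\PP|}\sum_{p\in\PP}\Ex\Bigl[\one_{\mathcal A}\min_Ih_p(0,Je_I)\Bigr]\ge cJ\bigl(\Pr(\mathcal A)-o(1)\bigr).
\]
\end{proposition}
\begin{proof}
Put $k=\lceil2n^4\log N/(J\log\log N)\rceil\le|\PP|$. Proposition \ref{prop:separation} applies to any $\QQ\subset\PP$ of size $k$. We have $F_0^\tau(X)\ge N^{-\varepsilon/4}$ outside an event of probability at most $N^{-\varepsilon/4}$. In that case $\iota(Z_\bt|Z_0)\ge\frac34\varepsilon\log N-O(1)$ for every choice of the cuts $I_p$.

Apply Lemma \ref{lem:info}(c) with $u=\frac14\varepsilon\log N$ to each of the at most $2^{nk}=N^{o(1)}$ choices. With probability $1-o(1)$ we obtain
\[
\sum_{p\in\QQ}\min_Ih_p(0,Je_I)\ge\frac{\varepsilon\log N}{3C\log\log N}\ge\frac{\varepsilon}{9Cn^4}\,Jk .
\]
Integrate over $\mathcal A$ and average over $\QQ$.
\end{proof}

\section{Incidences in the Heisenberg Group}\label{sec:incidence}
Let $\mathcal H_p$ be the group of upper unitriangular $3\times3$ matrices over $\Z/p^2$. For $u\in\mathcal H_p$ put
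\[
x=u_{12},\quad y=u_{23},\quad z=u_{13},\qquad\pi=(x,z-xy),\qquad\ell=(y,z).
\]
We regard $\pi$ as a point and $\ell$ as the line $\{(s,z-sy)\}$. Then $u$ corresponds to the incident pair $(\pi,\ell)$. Consider the ten functions obtained by reducing $u,\pi,\ell,x,y$ modulo $p^r$, for $r=1,2$. Given a probability measure $\nu$ on $\mathcal H_p$, the \emph{profile} of $u$ is the vector in $\R^{10}$ with coordinates $-\log_p\nu(f^{-1}f(u))$, where $f$ runs through these functions.

\begin{definition}
A vector $d\in\R^{10}$ is \emph{forbidden} if there is $\kappa>0$ with the following property. For all large $p$ and all $\nu$, the set of $u$ whose profile differs from $d$ by less than $\kappa$ in each coordinate has $\nu$-measure at most $p^{-\kappa}$.
\end{definition}

The forbidden vectors form an open set. For $\alpha,\beta,\gamma\in[0,1]^2$ let $d(\alpha,\beta,\gamma)$ be the vector whose five coordinates at level $r$ are
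\[
\sum_{j\le r}(\alpha_j+\beta_j+\gamma_j,\ \alpha_j+\gamma_j,\ \beta_j+\gamma_j,\ \alpha_j,\ \beta_j).
\]

\begin{proposition}\label{prop:forbidden}
The vector $d(\alpha,\beta,\gamma)$ is forbidden in each of the following cases.
\begin{enumerate}
\item[(i)] $\alpha_1>0$ and $\beta_1>\gamma_1$.
\item[(ii)] $\beta_1>0$ and $\alpha_1>\gamma_1$.
\item[(iii)] $0<\alpha_1=\beta_1=\gamma_1<1$.
\item[(iv)] $\alpha=\beta=\gamma=(1,0)$.
\end{enumerate}
\end{proposition}

We use the following known results. Write $e(s)=\exp(2\pi is/p^2)$.
\begin{itemize}
\item By Cauchy--Schwarz, $P$ points and $L$ lines in $\mathbb F_p^2$ have at most $\min(PL^{1/2}+L,\ LP^{1/2}+P)$ incidences.
\item If $P=L=M$, the number of incidences is at most $M^2/p+p^{1/2}M$, by Vinh \cite{Vinh}. For $M\le p^{15/11}$ it is $O(M^{22/15})$, by Stevens and de Zeeuw \cite[Theorem 3]{SdZ}.
\item By Bourgain \cite[Theorem 2]{Bourgain}, see also \cite{TZ}, there are absolute constants $k_0$ and $c_0>0$ with the following property. Let $\lambda_1,\dots,\lambda_{k_0}$ be independent and uniform on subsets of $\Z/p^2$, and let each lie in any given class modulo $p$ with probability at most $p^{-1/2}$. Then
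\begin{equation}\label{eq:bourgain}
|\Ex\,e(s\lambda_1\cdots\lambda_{k_0})|\ll p^{-c_0}\qquad(p\nmid s).
\end{equation}
\end{itemize}

\begin{proof}
Let $\kappa$ be small and $p$ large. Suppose that the set $E$ in the definition has measure greater than $p^{-\kappa}$. For each of the ten functions $f$,
\[
p^{d_f-2\kappa}\le|f(E)|\le p^{d_f+\kappa}.
\]
If $f'$ factors through $f$, the fibers of $f(E)\to f'(E)$ have at most $p^{d_f-d_{f'}+2\kappa}$ elements.

\subsubsection*{Incidences modulo $p$.}
Up to factors $p^{O(\kappa)}$, we have $p^{\alpha_1+\gamma_1}$ points and $p^{\beta_1+\gamma_1}$ lines with at least $p^{\alpha_1+\beta_1+\gamma_1}$ incidences. In cases (i) and (ii) this contradicts the Cauchy--Schwarz bound. In case (iii) it contradicts the bound of Stevens and de Zeeuw if $\alpha_1<2/3$, and that of Vinh otherwise.

\subsubsection*{Large Fourier coefficients modulo $p^2$.}
Consider case (iv). We write $\lesssim$ for an inequality up to a factor $O(p^{O(\kappa)})$, with absolute constants. Let $E_x,E_y,E_\pi,E_\ell$ be the images of $E$ modulo $p^2$. The sets $E_x$ and $E_y$ have $\gtrsim p$ elements, with $\lesssim1$ in each class modulo $p$. The fibers of $E_\pi\to E_x$ and $E_\ell\to E_y$ have $\lesssim p$ elements. For $\lambda\in\Z/p^2$ put
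\[
f_\lambda(x)=\sum_{(x,v)\in E_\pi}e(\lambda v),\quad
g_\lambda(y)=\sum_{(y,z)\in E_\ell}e(-\lambda z),\quad
\phi(\lambda)=\Ex\,e\bigl(\lambda(x-x')(y-y')\bigr),
\]
where $x,x'\in E_x$ and $y,y'\in E_y$ are uniform and independent in the last formula. The fourth powers of the singular values of $(e(\lambda xy))_{E_x\times E_y}$ sum to $|E_x|^2|E_y|^2\phi(\lambda)$. In particular $0\le\phi\le1$. Counting the solutions of $v+xy=z$ gives
\[
p^3\lesssim|E|\le p^{-2}\sum_{\lambda,x,y}f_\lambda(x)g_\lambda(y)e(\lambda xy)
\lesssim p^{-1}\sum_\lambda\|f_\lambda\|_2\|g_\lambda\|_2\,\phi(\lambda)^{1/4}.
\]
Each product $\|f_\lambda\|_2\|g_\lambda\|_2$ is $\lesssim p^3$, and by Parseval their sum is $\lesssim p^4$. Hence $\phi\gtrsim1$ on a set $\Lambda$ with $|\Lambda|\gtrsim p$. The sum of $\phi$ over a class modulo $p$ is at most
\begin{equation}\label{eq:class}
p\,\Pr\bigl(p\mid(x-x')(y-y')\bigr)\lesssim1 .
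\end{equation}
So $\Lambda$ has $\lesssim1$ elements in each class, and we may assume that it consists of units.

\subsubsection*{Multiplicative structure.}
Put $\psi(s)=|\Ex\,e(sy)|^2$. Then $\phi(\lambda)=\Ex\,\psi(\lambda(x-x'))$ and $\sum_s\psi(s)=p^2/|E_y|\lesssim p$. For a suitable $x'$, let $\Xi$ be the set of units in $E_x-x'$. Then $\gtrsim p^2$ pairs in $\Lambda\times\Xi$ have their product in a set $\{\psi\gtrsim1\}$, which has $\lesssim p$ elements.

Write $\widehat\Lambda(\chi)=\sum_{\lambda\in\Lambda}\chi(\lambda)$ for characters $\chi$ of $(\Z/p^2)^\times$, and likewise for $\Xi$. By Cauchy--Schwarz, $\Ex_\chi|\widehat\Lambda|^2|\widehat\Xi|^2\gtrsim p^3$. Since $\Ex_\chi|\widehat\Xi|^4\le|\Xi|^3$, it follows that $\Ex_\chi|\widehat\Lambda|^4\gtrsim p^3$. Put $r=k_0+1$. As $\Ex_\chi|\widehat\Lambda|^2=|\Lambda|\lesssim p$, H\"older's inequality gives $\Ex_\chi|\widehat\Lambda|^{2r}\gtrsim p^{2r-1}$. This says that for independent uniform $\lambda_j\in\Lambda$ the element
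\[
\omega=\lambda_1\cdots\lambda_r\lambda_{r+1}^{-1}\cdots\lambda_{2r-1}^{-1}
\]
lies in $\Lambda$ with probability $\gtrsim1$. Thus $\Ex\,\phi(\omega)\gtrsim1$. On the other hand, condition on all variables except $\lambda_1,\dots,\lambda_{k_0}$. Then \eqref{eq:bourgain} and \eqref{eq:class} give $\Ex\,\phi(\omega)\lesssim p^{-c_0}+p^{-1}$. For small $\kappa$ this is a contradiction.
\end{proof}

\section{Rigidity of Information Functions}\label{sec:rigidity}

\subsection{Passing to the Limit}
Let $i,j,k$ be distinct. A shape $t$ is a \emph{corner} at $(i,j,k)$ if some translate has zeros at $ij$, $jk$, $ik$, and all its other off-diagonal entries are at least $2$. For $r=1,2$, increase the entries $(t_{ij},t_{jk},t_{ik})$ by
\[
(r,r,r),\quad(r,0,r),\quad(0,r,r),\quad(r,0,0),\quad(0,r,0).
\]
The ten resulting matrices are shapes. We call them the \emph{extensions} of the corner.

\begin{definition}
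An \emph{information function} is a random family $h(t,t')$, indexed by shapes $t\le t'$, with the following properties, the first three holding almost surely.
\begin{enumerate}
\item[(I1)] $0\le h(t,t')\le|t'|-|t|$ and $h(t,t')+h(t',t'')=h(t,t'')$.
\item[(I2)] $h(s,s\vee t')\le h(t,t')$ whenever $t\le s$ and $t\le t'$.
\item[(I3)] For each corner $t$, the vector of values $h(t,t')$ at its extensions $t'$ is not forbidden.
\item[(I4)] The law of $h$ is invariant under translation by any $\xi\in\Z^n$ with $\sum\xi_i=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:limit}
Choose $p\in\PP$ uniformly and independently of $(\tau,X)$. As $N\to\infty$ each variable $h_p(t,t')$ is uniformly integrable, and every limit in law of the family $h_p$ is an information function.
\end{lemma}
\begin{proof}
Uniform integrability and (I1) follow from \eqref{eq:index}, \eqref{eq:info} and Lemma \ref{lem:info}(a). Since $Z_{p,s\vee t'}$ is equivalent to the pair $(Z_{p,s},Z_{p,t'})$, Lemma \ref{lem:info}(b) gives (I2). Property (I4) follows from \eqref{eq:stationary}.

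Let $t$ be a corner. After conjugation by a diagonal matrix, the reduction of $K_{p,t}$ modulo $p^2$ is the semidirect product of $\mathcal H_p$, in the rows and columns $i,j,k$, with the diagonal group. For an extension $t'$, the group $K_{p,t'}$ contains both the kernel of reduction and the diagonal group. Right multiplication by the root group $U_{23}<\mathcal H_p$ has complete invariant $\pi$, and right multiplication by $U_{12}$ has complete invariant $\ell$. Hence the cosets $gK_{p,t'}$, for the ten extensions, are the fibers of the ten functions of \S\ref{sec:incidence}.

Conditionally on $Z_{p,t}$, the vector $(h_p(t,t'))_{t'}$ is therefore the profile of a $\nu$-random element, for some $\nu$. So each forbidden vector has an open neighborhood of limiting probability zero. Countably many of these cover the forbidden set, which proves (I3).
\end{proof}

\subsection{Product Structure}
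Let $h$ be an information function, and let $e_{ij}$ denote the matrix units. For $i\ne j$ and $a\in\Z$ define the \emph{slope}
\[
s_{ij}(a)=\inf\{h(t,t+e_{ij}):t\text{ and }t+e_{ij}\text{ are shapes},\ t_{ij}=a\}\in[0,1].
\]
The admissible $t$ are closed under $\vee$, and $h(t,t+e_{ij})$ is non-increasing in $t$ by (I2). The slope is thus the limit as the other off-diagonal entries of $t$ tend to infinity.

\begin{lemma}\label{lem:product}
Almost surely, for all distinct $i,j,k$ and all $a,b\in\Z$, the vector $d(\alpha,\beta,\gamma)$ is not forbidden, where
\[
\alpha_r=s_{ij}(a+r-1),\qquad\beta_r=s_{jk}(b+r-1),\qquad\gamma_r=s_{ik}(a+b+r-1).
\]
\end{lemma}
\begin{proof}
We may take $(i,j,k)=(1,2,3)$. Consider integer triples $\omega=(a,b,c)$ with $c\le a+b$. Let $t^{M,R}(\omega)$ have the entries $a,b,c$ at $12,23,13$, and the entry $M+R(l-l')$ at every other off-diagonal position $(l,l')$. This is a shape if $|a|,|b|,|c|\le R$ and $M$ is large in terms of $R$. For $\omega\le\omega'$ put
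\[
\bar h(\omega,\omega')=\lim_{M\to\infty}h\bigl(t^{M,R}(\omega),t^{M,R}(\omega')\bigr).
\]
By (I2) the limit exists, and it is unchanged if the remaining entries tend to infinity in any other admissible way. So $\bar h$ is additive, and its law is invariant under the translations in (I4). Let $\partial_a,\partial_b,\partial_c$ denote its values on unit steps in the three coordinates.

By (I2) the sequence $\partial_a(a,b+3L,c+3L)$, $L\ge0$, decreases to $s_{12}(a)$. Translation by $(1,1,-2,0,\dots,0)$ shows that all its terms have the same law. It is therefore almost surely constant, and $\partial_a(a,b,c)=s_{12}(a)$. Translation by $(2,-1,-1,0,\dots,0)$ gives $\partial_b(a,b,c)=s_{23}(b)$ in the same way. Additivity around unit squares now shows that $\partial_c(a,b,c)$ does not change when $a$ or $b$ increases. Letting $a,b\to\infty$ gives $\partial_c(a,b,c)=s_{13}(c)$.

For large $M$ the shape $t^{M,R}(a,b,a+b)$ is a corner. We have shown that its vector in (I3) converges to $d(\alpha,\beta,\gamma)$. The lemma follows because the forbidden set is open.
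\end{proof}

\subsection{The Dichotomy}
Let $\mathcal E$ be the event that for every cut $I$ there are $i\in I$ and $j\notin I$ with $s_{ij}\not\equiv0$.

\begin{theorem}\label{thm:rigidity}
Let $h$ be an information function.
\begin{enumerate}
\item[(a)] Almost surely on $\mathcal E$, we have $h(0+\xi,Je_I+\xi)=J|I||I^c|$ for all cuts $I$, all $J\ge1$ and all $\xi\in\Z^n$.
\item[(b)] $\Ex[\one_{\mathcal E^c}\min_Ih(0,Je_I)]=o(J)$ as $J\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{All slopes equal $1$ on $\mathcal E$.}
Put $S_{ij}=\{a:s_{ij}(a)>0\}$. By Lemma \ref{lem:product} and Proposition \ref{prop:forbidden}(i), (ii), for distinct $i,j,k$,
\begin{equation}\label{eq:rules}
\begin{aligned}
a\in S_{ij}&\implies s_{jk}(b)\le s_{ik}(a+b)\text{ for all }b,\\
b\in S_{jk}&\implies s_{ij}(a)\le s_{ik}(a+b)\text{ for all }a.
\end{aligned}
\end{equation}
In particular $S_{ij}+S_{jk}\subset S_{ik}$. On $\mathcal E$ the directed graph of pairs with $S_{ij}\ne\emptyset$ is strongly connected. So all the sets $S_{ij}$ are nonempty.

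We use the following consequence of (I4). Fix $l\in\Z$. The event that $s_{ij}(a)\le s_{ij}(a+l)$ for all $a$ is translation invariant. As $n\ge3$, there is $\xi$ of sum zero with $\xi_i-\xi_j=l$. So both sides have the same integral over this event, and almost surely on it they are equal.

Take $a\in S_{ij}$ and $a'\in S_{ji}$. Then $s_{jk}(b)\le s_{ik}(a+b)\le s_{jk}(a+a'+b)$ for all $b$. Hence equality holds in the first line of \eqref{eq:rules}. The second line is treated in the same way, using $S_{kj}$. For $a\in S_{ij}$ and $b\in S_{jk}$ we conclude that
\[
s_{ij}(a+r)=s_{jk}(b+r)=s_{ik}(a+b+r)\qquad(r=0,1).
\]
The common value for $r=0$ is $1$, by Proposition \ref{prop:forbidden}(iii). The value for $r=1$ is then nonzero by (iv), so it is also $1$. Thus $s_{ij}$ takes the value $1$ and is non-decreasing. By the preceding paragraph $s_{ij}\equiv1$.

\emph{Proof of (a).}
The property that all slopes equal $1$ is preserved by translation, so we may take $\xi=0$. Consider the matrices with zero diagonal, entries in $[0,J]$ on $I\times I^c$, and all other entries equal to $J$. They are all shapes. Let $s$ be the smallest one; the largest is $s\vee Je_I$. These two are joined by $J|I||I^c|$ unit steps, on each of which $h\ge1$. By (I2), $h(0,Je_I)\ge J|I||I^c|$. The reverse inequality is in (I1).

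\emph{Proof of (b).}
The event $\mathcal E^c$ is the union of the invariant events $\mathcal N_I$ on which $s_{ij}\equiv0$ for all $(i,j)\in I\times I^c$. Fix $I$ and $\eta>0$. By dominated convergence there is an even $M$ with the following property. If $(i,j)\in I\times I^c$, $|t_{ij}|\le1$, and all other off-diagonal entries of $t$ are at least $M/2-1$, then
\begin{equation}\label{eq:step}
\Ex[\one_{\mathcal N_I}h(t,t+e_{ij})]\le\eta
\end{equation}
whenever $t$ and $t+e_{ij}$ are shapes.

Let $s$ be the shape with all off-diagonal entries $M$. Pass from $s$ to $s+Je_I$ in $J$ rounds, each of which raises the entries on $I\times I^c$ by one, in turn. All intermediate matrices are shapes. Consider a step that raises the entry $ij$ from $M+l$ to $M+l+1$. Translate it by $-l$ on the coordinates in $I$, and then by $-M/2$ at $i$ and $M/2$ at $j$. The entry $ij$ becomes $0$, and the other off-diagonal entries are at least $M/2$. We can give the translation vector sum zero by adding a constant vector and a vector of zeros and ones. So \eqref{eq:step} holds for every step, by (I4). Therefore
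\[
\Ex[\one_{\mathcal N_I}h(0,Je_I)]\le\Ex[\one_{\mathcal N_I}h(0,s+Je_I)]\le n^2M+n^2J\eta .\qedhere
\]
\end{proof}

\section{Equidistribution of Toric Poincar\'e Series}\label{sec:main}

\subsection{An Upper Bound for the Density}

\begin{theorem}\label{thm:flat}
Under the hypotheses of Theorem \ref{thm:main}, for every fixed $\eta>0$,
\[
\int_{[\T]}\int_{\{\Po\rho^\tau>(\log N)^\eta\}}\Po\rho^\tau\,dm\,d\tau\longrightarrow0
\]
as $N\to\infty$, uniformly in $\KK$ and $\rho$.
\end{theorem}
\begin{proof}
Put $L=(\log N)^\eta$. The integral is the probability of $\mathcal A=\{F_0^\tau(X)>L\}$. Suppose that it stays bounded below along a sequence of data with $N\to\infty$.

\subsubsection*{Maximal information occurs on $\mathcal A$.}
Choose $p\in\PP$ at random. By Lemma \ref{lem:limit}, along a subsequence $(\one_{\mathcal A},h_p)$ converges in law to a pair $(\one_{\mathcal A_\infty},h)$, where $h$ is an information function and $\Pr(\mathcal A_\infty)>0$. Proposition \ref{prop:growth} and Theorem \ref{thm:rigidity}(b) give
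\[
cJ\Pr(\mathcal A_\infty)\le\Ex\Bigl[\one_{\mathcal A_\infty}\min_Ih(0,Je_I)\Bigr]\le n^2J\Pr(\mathcal A_\infty\cap\mathcal E)+o(J).
\]
Hence $\Pr(\mathcal A_\infty\cap\mathcal E)>0$.

Let $\xi=(n-1,-1,\dots,-1)$ be the vector of valuations of $a_p$. Put
\[
t^\circ=0+\xi,\qquad t^*=0\vee t^\circ=ne_{\{1\}}=ne_{\{2,\dots,n\}}+\xi .
\]
By Theorem \ref{thm:rigidity}(a), $h(0,t^*)=h(t^\circ,t^*)=n(n-1)$ on $\mathcal E$. Fix $0<\kappa<\min(1,\eta/C)$. Let $\mathcal B_p$ be the part of $\mathcal A$ on which both $h_p(0,t^*)$ and $h_p(t^\circ,t^*)$ exceed $n(n-1)-\kappa$. These are open conditions. So the average of $\Pr(\mathcal B_p)$ over $p\in\PP$ stays bounded below.

\subsubsection*{The spectral gap excludes this.}
Write $F_0,F_\circ,F_*$ for $F_0^\tau,F^\tau_{p,t^\circ},F^\tau_{p,t^*}$. By \eqref{eq:index} and \eqref{eq:info}, on $\mathcal B_p$ we have $F_*\le2p^\kappa\min(F_0,F_\circ)$ at the point $X$. The event $\mathcal B_p$ depends only on $Z_{p,t^*}$, so its probability is computed with the density $F_*$. Hence
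\begin{align*}
\Pr(\mathcal B_p|\tau)&\le2p^\kappa\int_{\{F_0>L\}}\min(F_0,F_\circ)\,dm\\
&=2p^\kappa\int_0^\infty m\bigl(\{F_0>\max(u,L)\}\cap\{F_\circ>u\}\bigr)\,du .
\end{align*}
The first set is $K_p$-invariant and the second is $a_pK_pa_p^{-1}$-invariant. By \eqref{eq:gap} the integrand is at most
\[
L^{-1}m(F_\circ>u)+O\bigl(p^{-1}m(F_0>u)^{1/2}m(F_\circ>u)^{1/2}\bigr).
\]
Both $F_0$ and $F_\circ$ have integral $1$. Thus $\Pr(\mathcal B_p)\ll p^\kappa(L^{-1}+p^{-1})$. This tends to $0$ uniformly for $\log N\le p\le(\log N)^C$, a contradiction.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_\tau$ be the function $\operatorname{sign}(\Po\rho^\tau-1)$ minus its mean. It is $K_0$-invariant, $|f_\tau|\le2$, and
\[
\int_{[\T]}\|\Po\rho^\tau-1\|_1\,d\tau=\Ex f_\tau(X).
\]
Choose $\QQ\subset\PP$ of size $\lfloor(\log N)^{1/2}\rfloor$ and put
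\[
\Phi_\tau(x)=\frac1{|\QQ|}\sum_{p\in\QQ}f_{\tilde a_p\tau}(xa_p).
\]
By \eqref{eq:stationary}, $\Ex f_\tau(X)=\Ex\,\Phi_\tau(X)$. The term of index $p'$ has mean zero and is $K_p$-invariant for $p\ne p'$. So \eqref{eq:gap} gives
\[
\|\Phi_\tau\|_2^2\ll|\QQ|^{-1}+(\log N)^{-1}\ll(\log N)^{-1/2}.
\]
Let $\bt$ equal $t^*=ne_{\{1\}}$ on $\QQ$ and $0$ elsewhere. Then $\Phi_\tau$ is $K_\bt$-invariant, and by \eqref{eq:rhot}
\[
\Ex\,\Phi_\tau(X)=\int_{[\T]}\int_{[\G]}\Phi_\tau\,\Po\rho_\bt^\tau\,dm\,d\tau .
\]
The probability density $\rho_\bt$ has level $q\prod_{p\in\QQ}p^n\le N^2$. It satisfies $\rho_\bt\le N^{o(1)}\rho$ by \eqref{eq:index}. It therefore meets the hypotheses of Theorem \ref{thm:flat}, with $N^2$ and $\varepsilon/4$ in place of $N$ and $\varepsilon$. Split the last integral according to whether $\Po\rho_\bt^\tau$ exceeds $(\log N^2)^{1/8}$. The result is
\[
\Ex\,\Phi_\tau(X)\ll(\log N)^{1/8}(\log N)^{-1/4}+o(1)=o(1).\qedhere
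\]
\end{proof}

\section{Packets at the Optimal Scale}\label{sec:packets}

\subsection{Volume}
Let $[\T]g$ be a packet of maximal type. Let $T(q)<\T(\A_f)$ be the group of norm one elements of $\widehat\OO_\KK^\times$ congruent to $1$ modulo $q$. The maximal type condition gives $T(q)=\T(\A_f)\cap g_fK(q)g_f^{-1}$. Equip $\T(\A)$ with the product of $m_H$ and the Haar measure that gives $T(1)$ mass one. For this measure,
\begin{equation}\label{eq:volume}
\operatorname{vol}[\T]=D^{1/2+o(1)}.
\end{equation}
This is the Brauer--Siegel theorem for $\T$, cf.\ \cite[Theorem 4.8]{ELMV2}, and we recall the reason. The idele classes of $\KK$ of modulus one have volume $\asymp h_\KK\operatorname{Reg}_\KK=D^{1/2+o(1)}$. The norm maps them onto a subgroup of index at most $n$ in the corresponding group for $\Q$. The index of $[\T]$ in the kernel is the order of the obstruction to the Hasse norm principle, which is $O_n(1)$ by Tate--Nakayama duality. The change of local normalizations costs $[\widehat\Z^\times:\operatorname{Nr}\widehat\OO_\KK^\times]\le\prod_{p\mid D}[\Z_p^\times:\Z_p^{\times n}]=D^{o(1)}$.

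\subsection{Proofs of the Theorems on Packets}
\begin{proof}[Proof of Theorem \ref{thm:packets}]
Let $\rho$ be the density on $\T(\Q)\backslash\G(\A)$ of $sguk$, where $s\in S$, $u\in U$ and $k\in K(q)$ are uniform and independent. Then $F^\tau=\Po\rho^\tau$. Let $m_\T$ be the Haar measure on $\T(\A)$ that gives $[\T]$ mass one. We have
\[
\rho(y)\le\frac{m_\T\{s\in\T(\A):y\in sg\,(U\times K(q))\}}{\sigma\,m(U\times K(q))}.
\]
In the numerator, $g_\infty^{-1}s_\infty g_\infty$ lies in $H\cap g_\infty^{-1}y_\infty U^{-1}$, and $s_f$ lies in one coset of $T(q)$. Since $(q,D)=1$, we have $[T(1):T(q)]\ge\varphi(q)^{n-1}$. Also $[K(1):K(q)]\ll q^{n^2-1}$. As $U\subset\Omega$, we have $w(U)\gg1$, so $q\le D$ for large $D$. Now \eqref{eq:volume} gives
\[
\rho\le\sigma^{-1}D^{-1/2+o(1)}q^{n(n-1)}w(U)\le D^{-\varepsilon/2}.
\]
By Minkowski's second theorem there is $\theta\in\OO_\KK\setminus\Z$ with all conjugates $O(D^{1/2})$. It generates $\KK$, by primitivity. The element $g_\infty^{-1}\theta g_\infty$ lies in the fixed commutative algebra spanned by $H$, so its conjugates under $\Omega$ have norm $O(D^{1/2})$. Thus $\rho$ has height at most $D$ for large $D$. Apply Theorem \ref{thm:main} with $N=D$.
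\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
Take $B=\mathbf M_n(\Q)$ and $\OO=\mathbf M_n(\Z)$. We may fix the signature, and let $H$ be the group of norm one elements of $\KK\otimes\R$ acting on $\R^n$. A basis of an ideal lattice gives an embedding $\OO_\KK\subset\mathbf M_n(\Z)$. The orbit of this lattice under the ideles of norm one is then the image of a packet of maximal type. So $\mu_\KK$ is an average of the measures of such packets.

Apply Theorem \ref{thm:packets} to each of them with $S=[\T]$, $q=1$ and $U=B_\delta$. Its hypothesis holds, because $w(B_\delta)\ll\delta^{n-1}/\delta^{n^2-1}=\delta^{-n(n-1)}$. By uniformity, the density of $\mu_\KK$ convolved with the uniform measure on $B_\delta$ tends to $1$ in $L^1$. This density equals $\mu_\KK(xB_\delta)/m(xB_\delta)$ whenever $u\mapsto xu$ is injective on $B_\delta$. Since $\delta\to0$, that holds outside a set of measure $o(1)$.
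\end{proof}

\end{document}
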